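\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\bM}{\overline M}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vir}{\mathrm{vir}}

\title[Quantum Lefschetz for Gromov--Witten cycles]{A quantum Lefschetz theorem for Gromov--Witten cycles in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a smooth complete intersection in an arbitrary smooth projective variety $X$. We show that the Gromov--Witten cycles of $Y$, in every genus and degree, are given by universal formulas in the Gromov--Witten cycles of the linear sections of $X$. The formulas hold in Chow groups and require no K\"unneth decomposition. The proof uses a degeneration formula that involves only absolute Gromov--Witten cycles.
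\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
The quantum Lefschetz problem asks for the Gromov--Witten theory of a complete intersection $Y\subset X$ in terms of data attached to the polarized variety $X$. In genus zero, the virtual class of $Y$ is an Euler class on the space of stable maps to $X$ \cite{KKP}, and the problem is solved by \cite{CG}. This description fails in positive genus.

There are several approaches in higher genus. Fan--Lee \cite{FL} obtained a recursion for hypersurfaces by localization. It is subject to a degree bound, so it leaves the low degree invariants of each genus undetermined. Maulik--Pandharipande \cite{MP} proposed to degenerate $Y$ by factoring one of its equations. The degeneration formula then introduces the primitive cohomology of the double locus, and these classes do not extend over the next degeneration. For $X=\bbP^N$, Arg\"uz--Bousseau--Pandharipande--Zvonkine \cite{ABPZ} overcame this difficulty with nodal invariants, and they raised the question of other ambient spaces.

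Maulik--Ranganathan \cite{MR} proved that, in any simple normal crossings degeneration, the cohomological Gromov--Witten classes of the general fiber lie in the tautological span of those of the strata. They also proved that complete intersections in products of projective spaces, and in a class of toric varieties, have tautological Gromov--Witten cycles in Chow for ambient insertions. Their results in Chow rely on degenerations whose strata admit a K\"unneth decomposition of the diagonal. As they point out, the lack of such a decomposition is the obstacle to using double point degenerations in Chow.

In this paper, we treat an arbitrary ambient variety, in Chow, with no bound on the genus or the degree.

\subsection{Gromov--Witten cycles of complete intersections}
Let
\[
X\subset \bP:=\bbP^{N_1}\times\cdots\times\bbP^{N_r}
\]
be a smooth closed subvariety, and let $H_1,\ldots,H_r$ be the hyperplane classes. A \emph{hyperplane} of $\bP$ is the preimage of a hyperplane in one factor. A \emph{linear section} of $X$ is its intersection with finitely many general hyperplanes. In particular, $X$ is a linear section of itself.

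For a smooth subvariety $V\subset\bP$, the virtual class of stable maps of multidegree $d$, with descendants $\psi_1^{a_1}\cdots\psi_n^{a_n}$, pushes forward to a cycle
\[
\Omega^V_{g,n,d}(a)\in A_*(\bM_{g,n}\times V^n).
\]
A \emph{formula} combines such cycles using inclusions, diagonals, the classes $H_j$, and tautological operations on moduli spaces of curves. The precise definition is in Section \ref{sec:formulas}.

\begin{theorem}[=Theorem \ref{thm:main}]\label{intro:main}
Fix $r$, $\dim X$, multidegrees $k^1,\ldots,k^c\in\mathbb Z_{\geq0}^r$, and $(g,n,d,a)$. There is a formula $\Psi$, depending only on these data, with the following property. For every $X\subset\bP$ of this dimension and every smooth complete intersection $\iota:Y\hookrightarrow X$ of these multidegrees, the cycle
\[
\iota_*\Omega^Y_{g,n,d}(a)\in A_*(\bM_{g,n}\times X^n)
\]
is the value of $\Psi$ on the linear sections of $X$.
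\end{theorem}

Thus one collection of theories governs the complete intersections of all degrees in $X$. The theorem does not compute $Y$ from $X$ alone. Example \ref{ex:sharp} shows that no formula of this kind can do so.

As a statement about linear spans in cohomology, Theorem \ref{intro:main} is close to the result of \cite{MR}. The new points are that the identity holds modulo rational equivalence for every $X$, and that its coefficients do not depend on $X$. The second point gives a numerical reconstruction theorem, which for $X=\bbP^N$ is due to \cite{ABPZ}.

\begin{theorem}[=Theorem \ref{thm:num}]
The descendant invariants of $Y$ in every genus and multidegree, with insertions from $H^*(X)$, are determined by the descendant invariants of the linear sections of $X$, their cohomology rings, and the restriction maps. If $Y$ is a very ample divisor whose vanishing cohomology has infinite monodromy, the same holds for all insertions.
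\end{theorem}

\subsection{Relation to double point degenerations}
Suppose that a smooth variety degenerates to $W_1\cup_EW_2$ over an open subset of $\bbP^1$, and let $P=\bbP(N_{E/W_1}\oplus\cO)$. Let $\Omega$ collect the Gromov--Witten cycles of the general fiber, pushed forward to an ambient space. We arrange the absolute descendant cycles of $W_1$ and $W_2$ into vectors $A_1$ and $A_2$, and those of $P$ into a matrix $A_P$.

\begin{theorem}[=Theorem \ref{thm:dp}]\label{intro:dp}
There are universal matrices $G_1,G_2$, built from diagonals of $E$, its normal bundles and tautological classes, such that
\[
\Omega=(G_2A_2)^t\,(G_1A_PG_2^t)^{-1}\,(G_1A_1)
\]
in Chow.
\end{theorem}

This is a multiplicative analogue of the double point relation of Levine--Pandharipande \cite{LP}. The exchange of contact orders for descendants comes from \cite{MP} and \cite{HLR}. In our formula the relative cycles cancel, so they never have to be computed.

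Theorem \ref{intro:dp} cannot be iterated directly. Its right hand side couples several targets along their intersections, and in the next step all of them degenerate at once. We realize these targets as the torus fixed components of a single variety, a fiber product of conic bundles. Each conic bundle is a form of the master space of \cite{FL}. For a single target, diagonal insertions can be traded for nodes as in \cite{ABPZ}, and Theorem \ref{intro:dp} applies again.

\section{Preliminary}

We work over $\C$, with rational Chow groups. Smooth varieties have pure dimension, but may be disconnected or empty. For a torus $T$, we write $\K$ for the fraction field of $A^*_T(\mathrm{pt})$.

\subsection{Gromov--Witten cycles}
A \emph{grading} of a smooth projective variety $W$ is a finite list of line bundles, together with an integral combination of them that is ample. The \emph{degree} $d$ of a curve is the list of its intersection numbers with these bundles, and $|d|$ is its degree with respect to the ample combination. Subvarieties of $\bP$ are graded by $H_1,\ldots,H_r$.

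We always take $n\geq1$, and we declare $\bM_{0,1}$ and $\bM_{0,2}$ to be points. For $a\in\mathbb Z_{\geq0}^n$, set
\[
\Omega^W_{g,n,d}(a):=(\mathrm{st}\times\ev)_*\Big(\prod_{i=1}^n\psi_i^{a_i}\cap[\bM_{g,n}(W,d)]^{\vir}\Big)\in A_*(\bM_{g,n}\times W^n),
\]
where $\mathrm{st}$ is stabilization of the domain. We omit $a$ when it is zero. If $T$ acts on $W$ and on the grading bundles, these cycles are taken equivariantly. We use the splitting and divisor axioms in Chow \cite{Beh1}.

\subsection{Formulas}\label{sec:formulas}
Let $V\subset\bP$ be smooth, and let $\{D_i\}$ be hypersurfaces of $\bP$ that are \emph{transverse on $V$}. This means that for each finite set $J$ the stratum
\[
V_J:=V\cap\bigcap_{i\in J}D_i
\]
is smooth of codimension $|J|$ in $V$. We consider classes on $M\times V_{J_1}\times\cdots\times V_{J_l}$, where $M$ is a product of moduli spaces of stable curves. The factors $V_{J_i}$ are called \emph{legs}. The \emph{basic classes} are:
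\begin{itemize}
\item[(B1)] the cycles $\Omega^{V_J}_{g,n,d}(a)$;
\item[(B2)] push-forwards of monomials in the $H_j$ along small diagonals $V_J\to (V_J)^l$, $l\geq1$;
\item[(B3)] the graphs of the inclusions $V_J\subset V_{J'}$ for $J'\subset J$.
\end{itemize}
The \emph{operations} are:
\begin{itemize}
\item[(O1)] exterior product, and permutation of factors or markings;
\item[(O2)] \emph{contraction} of two legs $V_J$, that is, Gysin pull-back to the diagonal followed by push-forward along $V_J\to\mathrm{pt}$;
\item[(O3)] on the factor $M$, multiplication by tautological classes, and push-forward and pull-back along gluing maps, forgetful maps and maps to a point.
\end{itemize}

\begin{defn}
A \emph{formula} is a formal linear combination of composites of operations applied to basic classes. A class is \emph{expressible} in a collection of strata if it is the value of a formula that involves only those strata and depends only on the numerical data.
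\end{defn}

The numerical data are $r$, the dimension of $V$, the multidegrees of the hypersurfaces and line bundles involved, and the indices or formula defining the given class. Coefficients are rational unless we specify $\K$.

Contracting with (B2) and (B3), we can multiply a leg by a polynomial in the $H_j$, integrate it, or push it forward or pull it back along an inclusion. Since (O3) commutes with (O1) and (O2), every formula has a \emph{normal form}, in which the operations (O3) come last. A class built with (O1) and (O2) alone is called a \emph{network}.

Two remarks account for the uniformity of all the formulas below. First, the degrees of curves lie in a finitely generated monoid depending only on the numerical data, and we always sum over all splittings in this monoid. Second, virtual dimensions are bounded above in terms of the numerical data, because $K_V+(\dim V+1)\sum H_j$ is nef. Hence every power series in classes of positive codimension can be truncated at a uniform order.

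\begin{lemma}\label{lem:const}
Suppose that the strata occurring in a formula vary in smooth projective families over an open subset $U$ of an affine space, and that the uncontracted legs do not vary. Then the value of the formula is constant.
\end{lemma}
\begin{proof}
Performing the construction relative to $U$ gives a class on $U\times F$, where $F$ is the product of $M$ and the uncontracted legs. Its Gysin restrictions to the fibers are the values in question. The pull-back $A_*(F)\to A_*(U\times F)$ is surjective, so these restrictions agree.
\end{proof}

\begin{lemma}\label{lem:grr}
Let $\pi$ and $f$ be the universal curve and map over $\bM_{g,n}(V,d)$. Insert in $\Omega^V_{g,n,d}(a)$ a product of classes $\operatorname{ch}_k(R\pi_*f^*L)$, where the line bundles $L$ are restricted from $\bP$. The result is expressible in $V$.
\end{lemma}
\begin{proof}
We use the Grothendieck--Riemann--Roch computation of \cite{FP} and \cite[Appendix 1]{CG}. It writes $\operatorname{ch}_k(R\pi_*f^*L)$, capped with the virtual class, as a sum of three kinds of terms. They live on the space with one more marking, on the space itself, and on the spaces of maps with one distinguished node. Each is a universal polynomial in $\psi$-classes and evaluation pull-backs of $c_1(L)$, capped with the virtual class.

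The remaining Chern characters are compatible with forgetting a marking. At a node they split as the sum over the normalization minus $\operatorname{ch}(L)$ at the node. Also $\pi^*\psi_i^{b}=\psi_i^{b}-\sigma_{i*}\psi_i^{b-1}$ for $b\geq 1$, where $\sigma_i$ is the $i$-th section. The lemma follows from the splitting axiom, by induction on the number of Chern characters.
\end{proof}

\subsection{Formulas on a single target}
Let $W$ be a graded $T$-variety. A \emph{formula on $W$} is defined as above, with $W$ as the only stratum and with coefficients in $\K$. The equivariant first Chern classes of the grading bundles, which we call \emph{grading classes}, replace the $H_j$.

\begin{lemma}\label{lem:single}
Let $Z$ be a graded $T$-variety and $\iota:W\hookrightarrow Z$ a smooth invariant subvariety, graded by restriction. Take a formula on $W$ and push all its legs forward to $Z$. The result is a $\K$-linear combination of classes obtained from the cycles
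\[
\iota_*\Omega^W_{g,n,d}\in A^T_*(\bM_{g,n}\times Z^n),\qquad 2g-2+n>0,
\]
by (O1), (O3), multiplication of legs by grading classes, and integration of legs. The combination depends only on the given formula and the monoid of degrees.
\end{lemma}
\begin{proof}
We first remove descendants and unstable pairs $(g,n)$. Let $e_i$ be the $i$-th unit vector. If $2g-2+n>0$ and $a_i>0$, comparing $\psi_i$ with the class $\bar\psi_i$ on $\bM_{g,n}$ gives \cite{KM}
\begin{equation}\label{eq:psi}
\Omega_{g,n,d}(a)=\bar\psi_i\,\Omega_{g,n,d}(a-e_i)+\sum_{d'\neq0}\Omega_{0,2,d'}(a_i-1,0)\circ\Omega_{g,n,d-d'}(a-a_ie_i).
\end{equation}
Here $\circ$ contracts the second leg of the first factor with the $i$-th leg of the second. If $g=0$, $n\leq2$ and $d\neq0$, choose a grading class $\gamma$ with $\gamma\cdot d\neq0$. Multiplying the last leg of $\Omega_{0,n+1,d}(a,0)$ by $\gamma$ and integrating it gives
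\[
(\gamma\cdot d)\,\Omega_{0,n,d}(a)+\sum_{i:\,a_i>0}\gamma_i\,\Omega_{0,n,d}(a-e_i),
\]
where $\gamma_i$ is $\gamma$ on the $i$-th leg. We induct on $\sum a_i$, treating for each value the stable pairs first, then $(0,2)$, then $(0,1)$. This leaves only stable cycles without descendants.

The small diagonal in $W^3$ is $\Omega_{0,3,0}$. Hence every class (B2) is obtained from a tree of such cycles by multiplying some legs by monomials and integrating them. The monomials come from $Z$, so this last step can be done after push-forward to $Z$.

By the normal form, it remains to treat a connected network of stable cycles $\Omega_{g_v,n_v,d_v}$. Such a network is a stable graph $\Gamma$ with a degree $d_v$ at each vertex. We may assume that $\Gamma$ has a leg, by inserting $\Omega_{0,3,0}$ in an edge and integrating its third leg at the end. Let $N_{(d_v)}$ be the push-forward of the network to $Z$, and let $\xi_\Gamma$ be the gluing map. The splitting axiom says
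\[
\xi_\Gamma^*\,\iota_*\Omega_{g,n,d}=\sum_{\sum d_v=d}N_{(d_v)}.
\]
Now add extra legs at chosen vertices of $\Gamma$, multiply them by grading classes, integrate them, and forget the new markings. By the divisor axiom, we obtain $\sum p((d_v))N_{(d_v)}$ for any polynomial $p$ in the components of the $d_v$. There are finitely many splittings of $d$, so interpolation isolates each $N_{(d_v)}$.
\end{proof}

\section{A double point formula for Gromov--Witten cycles}\label{sec:dp}

Let $U\subset\bbP^1$ be an open neighborhood of $0$, and let $\mathcal W\to U$ be a flat projective family with smooth total space. Assume that the fibers $\mathcal W_t$, $t\neq0$, are smooth, and that
\[
\mathcal W_0=W_1\cup_EW_2
\]
is the reduced transverse union of two smooth varieties. Let $T$ act on $\mathcal W$ over $U$, and let $\phi:\mathcal W\to Z$ be an equivariant map to a graded $T$-variety. Degrees of curves are measured in $Z$. We assume:
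\begin{equation}\label{eq:hyp}
\text{$\phi$ is finite on $W_1$ and on $\mathcal W_t$ for $t\neq0$, and $E$ is $\phi$-ample on $W_2$.}
\end{equation}
If $T$ is trivial, any projective embedding of the family provides such a map.

Put $N_i=N_{E/W_i}$, so that $N_2=N_1^{-1}$. The bundle $P=\bbP(N_1\oplus\cO)$ has disjoint sections $E_1,E_2$ with normal bundles $N_1,N_2$. It maps to $Z$ through $E$.

\subsection{Matrices of cycles}
Fix $n\geq1$. Let $p,q$ be finite sets. A \emph{type} consists of a subset $I\subset\{1,\ldots,n\}$, a partition of $p\sqcup q\sqcup I$ into nonempty blocks $b$, a genus $g_b$ for each block, and a total degree $d$. It describes a possibly disconnected curve with a marking on every connected component. Its \emph{weight} is $|I|+\sum g_b+|d|$. Set
\[
\mathcal A(p,q):=\prod_{\text{types}}A^T_*\Big(\prod_b\bM_{g_b,b}\times E^p\times E^q\times Z^I\Big).
\]

We define a composition $\mathcal A(p,q)\times\mathcal A(q,q')\to\mathcal A(p,q')$ as follows. Take the exterior product, contract the legs labelled by $q$, glue the curves along $q$, stabilize, and add the degrees. The result is declared to be zero if the two sets $I$ meet, or if a connected component without markings appears. This composition is associative and uses only (O1)--(O3). The weight of a composite is at least the sum of the weights.

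For a finite, possibly empty sequence $\mu$ of positive integers, write $l(\mu)$ for its length and $|\mu|$ for its sum. A \emph{matrix} has entries $B(\nu,\mu)\in\mathcal A(p,q)$, where $p$ and $q$ index the terms of $\nu$ and $\mu$. We require invariance under reordering of these terms. Matrices are multiplied by
\begin{equation}\label{eq:prod}
(BB')(\nu,\rho)=\sum_\mu\frac{\prod_i\mu_i}{l(\mu)!}\,B(\nu,\mu)\circ B'(\mu,\rho).
\end{equation}
Vectors and transposes are defined in the same way. A \emph{tube} of order $k$ is a block of genus zero and degree zero joining two terms equal to $k$, with class $\frac1k[\Delta_E]$. The identity matrix is the sum of all products of tubes.

The following are sums, over all types and all distributions of the degree, of exterior products of connected Gromov--Witten cycles. The legs labelled by $I$ are pushed forward to $Z$.
\begin{itemize}
\item $R_i(\mu)$ is formed from relative stable maps to $(W_i,E)$ with contact orders $\mu$.
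\item $A_i(m,\nu)$ is formed from stable maps to $W_i$ with total intersection number $m$ with $E$. The marking of the term $\nu_j$ carries $(\nu_j-1)!\,\psi^{\nu_j-1}$, and its leg is pulled back to $E$. We call these markings \emph{descendants along $E$}.
\item $C_1((m,\nu),\mu)$ is formed from maps to $(P,E_2)$ with contact orders $\mu$, descendants $\nu$ along $E_1$, and intersection number $m$ with $E_1$. Exchanging $E_1$ and $E_2$ defines $C_2$.
\item $A_P((m,\nu),(m',\nu'))$ is formed from stable maps to $P$ with descendants $\nu,\nu'$ along $E_1,E_2$ and intersection numbers $m,m'$ with them.
\item $\Omega\in\mathcal A(\emptyset,\emptyset)$ is formed from stable maps to $\mathcal W_t$ for $t\neq0$.
\end{itemize}
By \eqref{eq:hyp}, each entry is a finite sum in each weight. When we multiply along an index $(m,\nu)$, we also sum over $m$.

\begin{lemma}\label{lem:deg}
We have $\Omega=R_2^tR_1$, $A_i=C_iR_i$ and $A_P=C_1C_2^t$.
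\end{lemma}
\begin{proof}
We use the cycle form of the degeneration formula \cite{Li}, \cite[Section 1.3]{KLR}. It states that the virtual class of the special fiber is a sum over bipartite graphs with ordered edges. A graph with contact orders $\mu$ contributes $\prod\mu_i/l(\mu)!$ times the glued diagonal pull-back of the product of the relative virtual classes of its vertices. The two sides and the double locus need not be connected (see \cite[Section 5]{AF}), and the construction is equivariant. Taking products over connected components gives the multiplication \eqref{eq:prod}.

Apply this to $\mathcal W$ and push forward to the constant target $Z$. As in Lemma \ref{lem:const}, the resulting class is the same on all fibers. This gives the first identity.

For the second, use the deformation of $W_i$ to the normal cone of $E$. The strict transform of $E\times\mathbb A^1$ is a Cartier divisor isomorphic to $E\times\mathbb A^1$. It meets the special fiber in the section $E_i\subset P$, away from $W_i$. Pull the descendant legs back to this divisor and project them to $E$. The target is again constant, and in the special fiber all descendant markings lie on $P$. This gives $A_i=C_iR_i$. The same argument for the deformation of $P$ to the normal cone of $E_1$ gives the third identity.
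\end{proof}

\subsection{The leading term}
We now invert the part of $C_i$ of weight zero.

\begin{lemma}\label{lem:lead}
There are matrices $G_i(\rho,(m,\nu))$, which vanish unless $m=|\rho|\geq|\nu|$, such that
\[
G_iC_i=1+(\text{terms of positive weight}).
\]
Their entries are given by universal formulas in the small diagonals of $E$ and $c_1^T(N_i)$.
\end{lemma}
\begin{proof}
Let $C^0$ be the part of $C_i$ of weight zero. Since $\phi$ is finite on $E$, it comes from genus zero maps to fibers of $P\to E$ with $I=\emptyset$. In particular $m=|\mu|$, and we omit $m$.

Consider a connected component with descendants $\nu$ and contact orders $\mu$, and put $l=l(\nu)+l(\mu)$. Its moduli space is the bundle over $E$ associated to $N_i$, with fiber the space of genus zero relative maps to $(\bbP^1,\infty)$. The fiber has the expected dimension $|\mu|+l-2$, and the virtual class is the fundamental class. The descendants have total codimension $|\nu|$. So the component contributes the small diagonal of $E$ times a universal element of $A^*(\bM_{0,l})[c]$, evaluated at $c=c_1^T(N_i)$. This element is homogeneous of degree
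\[
|\nu|-|\mu|-1\quad(l\geq3),\qquad |\nu|-|\mu|\quad(l=2),\qquad |\nu|-|\mu|+1\quad(l=1).
\]
All classes on $\bM_{0,l}$ are tautological. The degree must be nonnegative, so only two kinds of components with $|\nu|\leq|\mu|$ contribute.
\begin{enumerate}
\item $\nu=\mu=(k)$. The invariant $\langle\tau_{k-1}(\mathrm{pt})\mid(k)\rangle_0$ of $(\bbP^1,\infty)$ is $1/k!$ \cite{HLR}. Hence the contribution is the tube of order $k$.
\item $\nu=\emptyset$ and $\mu=(1)$. The contribution is $[E]$. We call this component a \emph{disk}.
\end{enumerate}

Let $\widetilde C$ be the part of $C^0$ without disks, and let $\Theta$ be the part consisting only of tubes and disks. Then
\[
C^0=\widetilde C\,\Theta,\qquad \widetilde C=1+S,
\]
where $S(\nu,\mu)=0$ unless $|\nu|>|\mu|$. Each entry of $\widetilde C^{-1}=\sum_j(-S)^j$ is therefore a finite sum. Define
\[
G_i(\rho,(m,\nu)):=\delta_{m,|\rho|}\,\widetilde C^{-1}(\rho,\nu).
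\]
Then $(G_iC^0)(\rho,\mu)=\delta_{|\rho|,|\mu|}\Theta(\rho,\mu)$. No disk can occur when $|\rho|=|\mu|$, so this is the identity matrix.
\end{proof}

\subsection{The formula}

\begin{theorem}\label{thm:dp}
The matrix $G_1A_PG_2^t$ is the identity plus terms of positive weight, and
\begin{equation}\label{eq:dp}
\Omega=(G_2A_2)^t\Big(\sum_{j\geq0}(1-G_1A_PG_2^t)^j\Big)(G_1A_1).
\end{equation}
In each weight, the right hand side is a finite sum.
\end{theorem}
\begin{proof}
Put $B_i=G_iC_i$. The class $E_1-E_2$ on $P$ is pulled back from $E$, and $\phi$ is finite on $E$. Hence, in bounded weight, $B_i(\rho,\mu)$ vanishes unless $|\rho|-|\mu|$ is bounded in absolute value. Matrices with this property form a ring that is complete for the weight filtration. By Lemma \ref{lem:lead}, the $B_i$ are invertible in this ring. By Lemma \ref{lem:deg},
\[
G_iA_i=B_iR_i,\qquad G_1A_PG_2^t=B_1B_2^t.
\]
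Since $\phi$ is finite on $W_1$, the vector $R_1$ has finitely many nonzero entries in each weight. So all sums are finite in each weight, and the right hand side of \eqref{eq:dp} equals
\[
R_2^tB_2^t(B_1B_2^t)^{-1}B_1R_1=R_2^tR_1=\Omega.\qedhere
\]
\end{proof}

The component of $\Omega$ of degree $d$ with the single block $\{1,\ldots,n\}$ of genus $g$ is $\phi_*\Omega^{\mathcal W_t}_{g,n,d}$.

\section{A single target for a system of strata}

\subsection{A conic bundle construction}\label{sec:conic}
Let $V\subset\bP$ be smooth. For $1\leq i\leq s$, let $L_i,L_i'$ be line bundles on $\bP$ and let $\sigma_i$ be a section of $L_i\otimes L_i'$. Assume that the zero divisors $D_i$ are transverse on $V$. Consider the hypersurface
\[
Q_i=\{xy=\sigma_iz^2\}\subset\bbP_V(L_i\oplus L_i'\oplus\cO)
\]
in the bundle of lines. It is a conic bundle over $V$, with singular fibers over $D_i$. We allow $L_i'=L_i^{-1}$ and $\sigma_i=1$, in which case $Q_i=\bbP(L_i\oplus\cO)$.

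Let $\C^*$ act on $(x,y,z)$ with weights $(1,-1,0)$, and let $\lambda_i$ be the equivariant parameter. The fixed loci are
\[
S_i^0=\{y=z=0\},\qquad S_i^\infty=\{x=z=0\},\qquad S_i^*=\{x=y=0\}.
\]
The first two are sections, and the third is a copy of $V\cap D_i$. Their normal bundles are $L_i^{-1}$, $L_i'^{-1}$ and $L_i\oplus L_i'$, with weights $\pm\lambda_i$. The class $\xi_i=[S_i^0]+[S_i^\infty]$ of $\{z=0\}$ is relatively ample, and
\[
[S_i^*]=(\xi_i+c_1(L_i)+\lambda_i)(\xi_i+c_1(L_i')-\lambda_i).
\]

\begin{defn}
The \emph{conic tower} over $V$ with data $(L_i,L_i',\sigma_i)$ is
\[
W:=Q_1\times_V\cdots\times_VQ_s,
\]
with its action of $T=(\C^*)^s$. It is graded by the $H_j$, the $S_i^0$ and the $S_i^\infty$.
\end{defn}

Transversality implies that $W$ is smooth. Its fixed locus is the disjoint union of the varieties
\[
F_\kappa=S_1^{\kappa_1}\times_V\cdots\times_VS_s^{\kappa_s}\cong V_{J(\kappa)},\qquad \kappa\in\{0,\infty,*\}^s,
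\]
where $J(\kappa)=\{i:\kappa_i=*\}$. We call the $F_\kappa$ the \emph{fixed components}, although they may be disconnected. The class $[F_\kappa]$ is a polynomial in the grading classes and the $\lambda_i$. The Euler class $e_T(N_\kappa)$ of the normal bundle and its inverse are polynomials in the $H_j$ over $\K$.

Let $W^{(i)}$ be the tower without the $i$-th factor. An irreducible invariant curve either lies in a fixed component, or is a component of a fiber of some $W\to W^{(i)}$ over a fixed point. Every curve degenerates to a sum of invariant ones. So the two uniformity remarks of Section \ref{sec:formulas} hold for $W$ as well.

We call $\kappa$ and $\kappa'$ \emph{adjacent} if they differ in exactly one place. In that case one of the two strata contains the other, and we write $\Gamma_{\kappa\kappa'}\in A_*(F_\kappa\times F_{\kappa'})$ for the graph of the inclusion.

\begin{lemma}\label{lem:graph}
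For adjacent $\kappa,\kappa'$, there is a degree $d$ such that the restriction of $\Omega^W_{0,2,d}$ to $F_\kappa\times F_{\kappa'}$ is $\Gamma_{\kappa\kappa'}$ times an invertible polynomial in the $H_j$ over $\K$.
\end{lemma}
\begin{proof}
Suppose that the labels differ in the $i$-th place. According as $\{\kappa_i,\kappa_i'\}$ is $\{0,*\}$, $\{*,\infty\}$ or $\{0,\infty\}$, let $d$ have intersection numbers $(1,0)$, $(0,1)$ or $(1,1)$ with $(S_i^0,S_i^\infty)$. Let its other components be zero.

An unmarked genus zero stable map of degree $d$ is an isomorphism onto a line in a singular fiber of $W\to W^{(i)}$ in the first two cases, and onto a whole fiber in the third. Its normal bundle is $\cO(-1)\oplus\cO^{\dim W-2}$ or trivial, respectively. So the moduli space $\mathcal M$ is smooth and unobstructed. The universal curve $\mathcal C$ is a smooth divisor in $W$, or $W$ itself, and
\[
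\Omega^W_{0,2,d}=[\mathcal C\times_{\mathcal M}\mathcal C].
\]
The variety $\mathcal C\times_{\mathcal M}\mathcal C$ meets $F_\kappa\times F_{\kappa'}$ along the graph. It is smooth there, because one of the two points is a smooth point of its fiber. The intersection is open in its fixed locus, hence reduced. In K-theory, the excess bundle is a combination of line bundles from $\bP$ with nonzero weights. The excess intersection formula gives the lemma.
\end{proof}

\subsection{Localization}
Let $\widetilde\Omega^\kappa_{g,n,d}(a)$ be the Gromov--Witten cycle of $F_\kappa$ with the additional insertion $e_T(R\pi_*f^*N_\kappa)^{-1}$. We call it a \emph{twisted cycle}. For curves in $F_\kappa$, the degree in $W$ and the multidegree in $\bP$ determine each other.

\begin{lemma}\label{lem:loc}
The restriction of $\Omega^W_{g,n,d}(a)$ to a product of fixed components is a sum over graphs. Each term is given by a universal formula over $\K$ in twisted cycles, classes (B2) on fixed components, and the classes $\Gamma_{\kappa\kappa'}$. On $(F_\kappa)^n$, the graph without edges contributes $\widetilde\Omega^\kappa_{g,n,d}(a)$, with each leg multiplied by $e_T(N_\kappa)$. All twisted cycles in the other terms have degrees $d'$ with $|d'|<|d|$.
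\end{lemma}
\begin{proof}
We apply virtual localization \cite{GP1}. Orbits move in families and can break, as in \cite{MM} and \cite{FL}.

In a fixed stable map, a component of the domain either maps to a fixed component, or covers an orbit closure with total ramification over its two fixed points. Consider a node on a component of the second kind. Its smoothing has weight zero in only one case: the two branches cover the two lines of a singular conic with the same degree. We regard such a pair as a single \emph{edge}. Every other component of the second kind is an edge by itself. The \emph{vertices} are the connected subcurves mapping to fixed components. The nodes at the ends of edges have nonzero smoothing weight, so the resulting decorated graph is locally constant on the fixed locus.

The ends of an edge map to adjacent fixed components $F_\kappa,F_{\kappa'}$. The edges of a given covering degree, with their ends marked, form an open and closed substack $\mathfrak E$ of the fixed locus in $\bM_{0,2}(W)$. Both evaluation maps factor through a proper map
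\[
\epsilon:\mathfrak E\to V_{J(\kappa)\cup J(\kappa')}.
\]
The fixed locus of a graph is a finite quotient of the fiber product of its vertex and edge spaces over the fixed components. The fixed part of the normalization sequence identifies its virtual class with the diagonal pull-back of the product of their virtual classes.

The moving part gives the usual factors. A vertex gives $e_T(R\pi_*f^*N_\kappa)^{-1}$, and an edge gives the inverse Euler class of the virtual normal bundle of $\mathfrak E$. Let $\omega$ denote the tangent class at an end of an edge. A node there gives $e_T(N_\kappa)/(\omega-\psi)$ or $e_T(N_\kappa)/(\omega+\omega')$. An end that is neither a node nor a marking gives $\omega$, and at a marked end the descendant class is $-\omega$. All denominators have nonzero weight, so they expand into finite sums of products of vertex classes and edge classes.

It remains to see that $\epsilon_*$ takes each edge class, capped with $[\mathfrak E]^{\vir}$, to a universal polynomial in the $H_j$ over $\K$. Each nonconstant $\sigma_i$ is the pull-back of a linear form under a Segre--Veronese map $\bP\to\bbP^{M_i}$. Hence $W$ is the restriction of a conic tower over $\bP\times\prod_i\bbP^{M_i}$, with data given by $L_i$, $\cO_{\bbP^{M_i}}(1)\otimes L_i^{-1}$ and these linear forms. The embedding of $V$ in this base is transverse to all strata.

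Edges have genus zero and are contracted in the base. So $\mathfrak E$, its virtual class, its virtual normal bundle and its tangent classes are all pulled back from this larger tower. The strata there are products of projective spaces, whose Chow rings are generated by hyperplane classes. The resulting polynomials are compatible with linear embeddings of the factors, so they depend only on the numerical data.

Finally, every edge has positive degree. This gives the last assertion.
\end{proof}

\subsection{Recovering the strata}
Let $\kappa(J)$ be the label equal to $*$ on $J$ and to $0$ elsewhere. We identify $V_J$ with $F_{\kappa(J)}$. A summand $L$ of $N_\kappa$ of weight $w=\pm\lambda_i$ contributes to the twisting the factor
\[
w^{-(L\cdot d+1-g)}\sum_{k\geq0}c_k(-R\pi_*f^*L)\,w^{-k}.
\]
We \emph{normalize} a twisted cycle by removing these leading powers of $w$. For a formula $\Phi$ in the strata $V_J$, let $\Phi^{\mathrm{tw}}$ be the class obtained by replacing each cycle (B1) with its normalized twisted cycle. It is a polynomial in $\lambda_1^{-1},\ldots,\lambda_s^{-1}$ whose constant term is the value of $\Phi$.

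\begin{prop}\label{prop:tower}
Let $W$ be a conic tower over $V$.
\begin{enumerate}
\item The restrictions of $\Omega^W_{g,n,d}(a)$ to products of fixed components are expressible over $\K$ in the strata $V_J$.
\item For every formula $\Phi$ in the strata, $\Phi^{\mathrm{tw}}$ is the restriction to fixed components of the value of a formula on $W$. This formula depends only on $\Phi$ and the numerical data.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from Lemmas \ref{lem:loc} and \ref{lem:grr}.

For (2), let $\mathcal R$ be the collection of restrictions of values of formulas on $W$ to products of fixed components. It is closed under $\K$-linear combinations, (O1), (O3), and multiplication of legs by the $H_j$. It is also closed under (O2). Indeed, contracting two restricted legs along $F_\kappa$ is the same as multiplying one of the original legs by $[F_\kappa]$ and contracting along $W$.

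The small diagonal of $W^l$ restricts to that of $(F_\kappa)^l$ times $e_T(N_\kappa)^{l-1}$. So $\mathcal R$ contains the classes (B2). By Lemma \ref{lem:graph} it contains the $\Gamma_{\kappa\kappa'}$, and by composition the classes (B3).

It remains to show that all twisted cycles lie in $\mathcal R$. We induct on $|d|$. Restrict $\Omega^W_{g,n,d}(a)$ to $(F_\kappa)^n$ and apply Lemma \ref{lem:loc}. The terms with edges lie in $\mathcal R$ by induction. Hence so does the remaining term, and we divide it by the invertible classes $e_T(N_\kappa)$.
\end{proof}

\section{A quantum Lefschetz theorem}

Let $X\subset\bP$ be smooth. An \emph{arrangement} on $X$ is a countable collection of hyperplanes $\Lambda_i$, infinitely many from each factor, that are transverse on $X$. Very general hyperplanes form an arrangement by Bertini's theorem. For $V\subset X$, we now write $V_J=V\cap\bigcap_{i\in J}\Lambda_i$.

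In Sections \ref{sec:degen} and \ref{sec:ind}, we fix an arrangement and a hypersurface $Y=X\cap\{f=0\}$ of multidegree $k=(k_1,\ldots,k_r)$. We assume that $\{f=0\}$ and the $\Lambda_i$ together are transverse on $X$. A \emph{$Y$-class} is the value of a formula in the strata $Y_J$, with each leg $Y_J$ pushed forward to $X_J$.

\subsection{Degenerating the hypersurface}\label{sec:degen}
Suppose that $k\neq0$, and consider a $Y$-class involving only $\Lambda_1,\ldots,\Lambda_s$. Choose $j$ with $k_j>0$, and another member $\Lambda_0=\{\ell=0\}$ of the arrangement from the $j$-th factor. Let $f'$ be a very general form of multidegree $k-e_j$. Then the zero loci of $f$ and $f'$ and the $\Lambda_i$ are transverse on $X$. Put
\[
Y'=X\cap\{f'=0\},\qquad D=Y'\cap\Lambda_0,\qquad B=D\cap Y.
\]

\begin{lemma}\label{lem:step}
The given $Y$-class is expressible in the strata $X_J$ and $Y'_J$ with $J\subset\{0,\ldots,s\}$, and $B_J$ with $J\subset\{1,\ldots,s\}$.
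\end{lemma}
\begin{proof}
Let $Z$ be the conic tower over $X$ with data $(\cO(\Lambda_i),\cO,\ell_i)$, $1\leq i\leq s$, where $\ell_i$ defines $\Lambda_i$. For $V\subset X$ transverse to these hyperplanes, the preimage $Z_V\subset Z$ is the corresponding tower over $V$.

\emph{Step 1: reduction to the cycles of $Z_Y$.}
Let $\Phi$ be the formula defining the $Y$-class. By Proposition \ref{prop:tower}(2), $\Phi^{\mathrm{tw}}$ is the restriction of a formula on $Z_Y$. The divisor $Z_Y$ is transverse to the fixed components of $Z$. So restriction to fixed components commutes with push-forward along $\iota:Z_Y\hookrightarrow Z$. We now apply Lemma \ref{lem:single}, and compute integrals over $Z$ by localization. It follows that the push-forward of $\Phi^{\mathrm{tw}}$ is given by a formula over $\K$ in the restrictions of the cycles
\begin{equation}\label{eq:goal}
\iota_*\Omega^{Z_Y}_{g,n,d}
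\end{equation}
to products of fixed components of $Z$.

It suffices to show that these restrictions are expressible over $\K$ in the stated strata. Indeed, we can then apply to the coefficients a $\Q$-linear map $\K\to\Q$ that sends $1$ to $1$ and all other monomials in the $\lambda_i^{-1}$ to $0$. This recovers $\Phi$ from $\Phi^{\mathrm{tw}}$.

\emph{Step 2: the family.}
Consider the divisor
\[
\{u^2f'\ell=t^2f\}\subset Z\times\bbP^1_{[u:t]}.
\]
Its fiber at $u=0$ is $Z_Y$. Let $\mathcal W$ be its strict transform in the blow-up along $\{f'=\ell=t=0\}$. Near $t=0$ we set $u=1$. Away from the center, $\mathcal W$ is smooth over the base along $t=0$. Over the center there are three charts.
\begin{itemize}
\item In the chart $f'=tx$, $\ell=ty$, the equation is $xy=f$. This is smooth over the base along $t=0$, by transversality.
\item In the chart $\ell=f'y$, $t=f'z$, the equation is $y=fz^2$. This is smooth along $t=0$, and $t=f'z$ is a product of two local coordinates.
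\item The third chart is symmetric to the second.
\end{itemize}
Let $U\subset\bbP^1$ consist of $t=0$ and the points over which $\mathcal W$ is smooth. Over $U$ we obtain a family as in Section \ref{sec:dp}, with
\[
W_1=Z_{Y'}\sqcup Z_{X\cap\Lambda_0},\qquad W_2=Z_D\times_D\{xy=fz^2\},\qquad E=Z_D\sqcup Z_D.
\]
Here $W_2$ is the conic tower over $D$ with the additional datum $(\cO(Y'),\cO(\Lambda_0),f)$, and $E=\{z=0\}$. So the projection $\phi:\mathcal W\to Z$ satisfies \eqref{eq:hyp}. The normal bundle $N_1$ is $\cO(\Lambda_0)$ on one copy of $Z_D$ and $\cO(Y')$ on the other. Thus $P$ is a disjoint union of two conic towers over $D$, with additional datum $(N_1,N_1^{-1},1)$.

\emph{Step 3: the terms of the double point formula.}
Theorem \ref{thm:dp} writes \eqref{eq:goal} in terms of the absolute cycles of $W_1$, $W_2$ and $P$, with each leg either pulled back to $E$ or pushed forward to $Z$. The intersection numbers $m$ are linear functions of the degrees in these towers. So the range of summation depends only on the numerical data.

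The fixed components of $W_1$, $W_2$ and $P$ are among the strata in the statement. We apply Proposition \ref{prop:tower}(1) to them, using the torus $T\times\C^*$ for $W_2$ and $P$. The additional factor acts trivially on $E$ and $Z$. The fixed components of $E$ are fixed components of these towers, which takes care of the legs pulled back to $E$. For a leg pushed forward to $Z$ and a fixed component $F'\subset Z$, we use
\[
(\phi_*\alpha)|_{F'}=e(N_{F'})\sum_{\phi(F)\subset F'}\phi_*\frac{\alpha|_F}{e(N_F)},
\]
where the Euler classes are equivariant and each $F\to F'$ is an inclusion of strata.

The classes obtained are polynomial in the additional equivariant parameter $\lambda_0$. We set $\lambda_0=0$ by taking the constant term of the Laurent expansion of each coefficient at $\lambda_0=0$. Finally, a contraction along $E$ is the sum of the contractions along its fixed components, weighted by inverse Euler classes. The entries of $G_1$ and $G_2$ restrict to formulas in the classes (B2). Hence every term of \eqref{eq:dp} is expressible over $\K$, as required.
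\end{proof}

\subsection{The induction}\label{sec:ind}
The stratum $B$ still involves the equation $f$, but it is a hypersurface in a variety of smaller dimension. This makes the recursion terminate.

\begin{prop}\label{prop:ind}
Every $Y$-class is expressible in the linear sections $X_J$. The additional hyperplanes needed come from the factors with $k_j>0$.
\end{prop}
\begin{proof}
We induct on $(\dim X,\sum k_j)$ in lexicographic order. If $\dim X\leq 0$ or $k=0$, then $Y$ is empty and there is nothing to prove. Otherwise, apply Lemma \ref{lem:step} and put the resulting formula in normal form.

Consider one of its networks. Every inclusion of $B_J$ in a stratum $X_{J'}$ or $Y'_{J'}$ factors through $D_J$, and no uncontracted leg is a stratum of $B$. Factor the graphs (B3) accordingly, and cut the network at these copies of $D_J$. The part containing the strata of $B$ is then a $B$-class for the hypersurface $B\subset D$, with respect to the arrangement without $\Lambda_0$. Since $\dim D=\dim X-2$, it is expressible in the strata $D_J=Y'_{J\cup\{0\}}$.

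We now have a formula in the strata $X_J$ and $Y'_J$ only. Put it in normal form again. Every inclusion $Y'_J\subset X_{J'}$ factors through $X_J$. So the part of each network containing the strata of $Y'$ is a $Y'$-class. Since $Y'$ has multidegree $k-e_j$, this class is expressible in the $X_J$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\iota:Y\hookrightarrow X$ be a smooth complete intersection of divisors of multidegrees $k^1,\ldots,k^c\in\mathbb Z^r_{\geq0}$. Then $\iota_*\Omega^Y_{g,n,d}(a)$ is the value of a formula in the linear sections of $X$, which depends only on $r$, $\dim X$, the $k^i$ and $(g,n,d,a)$. The same holds for any formula in the single stratum $Y$, with its legs pushed forward to $X$.
\end{theorem}
\begin{proof}
The equations of smooth complete intersections form an open subset of $\bigoplus_iH^0(X,\cO(k^i))$. By Lemma \ref{lem:const}, we may assume that $Y$ is cut out by very general forms on $\bP$. Let
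\[
Y=Y^c\subset Y^{c-1}\subset\cdots\subset Y^0=X
\]
be the partial intersections, and choose a very general arrangement. Apply Proposition \ref{prop:ind} to $Y^c\subset Y^{c-1}$ and push the legs forward to $Y^{c-2}$. The result is a $Y^{c-1}$-class, so we can repeat the argument until we reach $X$. By Lemma \ref{lem:const} again, the final value does not depend on the choice of general hyperplanes.
\end{proof}

\subsection{Numerical invariants}
Invariants are summed over the curve classes of a given multidegree. Cohomology rings are taken with their integration maps and the classes $H_j$.

\begin{theorem}\label{thm:num}
The descendant invariants of $Y$ with insertions from $H^*(X)$ are determined by the descendant invariants of the linear sections of $X$, their cohomology rings, and the restriction maps. If $Y$ is a very ample divisor whose vanishing cohomology has infinite monodromy, the same holds for all insertions.
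\end{theorem}
\begin{proof}
Put the formula of Theorem \ref{thm:main} in normal form, and integrate it against the insertions. Sums of exterior products of tautological classes are preserved by (O3) \cite[Appendix A]{GP2}. By the projection formula, we obtain integrals of networks against such classes. In cohomology, the diagonals and graphs have K\"unneth decompositions determined by the given data. We are left with integrals of cycles of linear sections against tautological classes. These reduce to descendant invariants by the splitting axiom, compatibility with forgetful maps, and \eqref{eq:psi}.

For the second statement, we use the monodromy argument of \cite{ABPZ}. There is an orthogonal decomposition $H^*(Y)=\iota^*H^*(X)\oplus H_{\mathrm{van}}$. By Deligne \cite[Section 4.4]{Del}, the monodromy group of a Lefschetz pencil, if infinite, is Zariski dense in the orthogonal or symplectic group of $H_{\mathrm{van}}$. With the ambient insertions fixed, the Gromov--Witten invariants give an invariant multilinear form on $H_{\mathrm{van}}$.

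By the first fundamental theorem of invariant theory and complete reducibility, this form is determined by its complete contractions with the class $\Delta_{\mathrm{van}}$ dual to the pairing. The difference $[\Delta_Y]-\Delta_{\mathrm{van}}$ comes from $H^*(X\times X)$, and is determined by the ring $H^*(X)$ and the class of $Y$. Contractions with $[\Delta_Y]$ are covered by the last sentence of Theorem \ref{thm:main}.
\end{proof}

\subsection{Examples}

\begin{example}[The linear sections are necessary]\label{ex:sharp}
Take $r=1$, $\dim X=2$ and $Y\in|kH|$ with $k\geq1$. We show that the formula of Theorem \ref{thm:main} cannot always be chosen to involve only the stratum $X$.

Let $X$ range over projectively embedded abelian surfaces. Fix a value $h_0$ of $H^2$ that occurs, and set $d=kh_0$ and $g=1+k^2h_0/2$. Consider the number
\[
\int_{[\bM_{g,1}(Y,d)]^{\vir}}\ev^*H.
\]
If $H^2=h_0$, the moduli space is $Y$ and is unobstructed, so the number is $d$. If $H^2>h_0$, the moduli space is empty.

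On the other hand, the cohomological Gromov--Witten classes of $X$ vanish in nonzero degree. In degree zero they are universal tautological classes times small diagonals, because $T_X$ is trivial. So any number computed by a formula in $X$ alone is a polynomial in $H^2$. This polynomial would have infinitely many zeros without being zero, a contradiction.
\end{example}

\begin{example}[Cyclic covers]
Let $L$ be a globally generated line bundle on a smooth projective variety $V$. Let $Y\to V$ be a cyclic cover of degree $k$ branched along a smooth member of $|L^k|$. The tautological bundle $\cO(1)$ on the projective completion $X$ of $L$ is globally generated, and $Y\in|\cO(k)|$. General members of $|\cO(1)|$ are graphs of sections of $L$, and $j$ of them meet in a copy of the zero locus of $j-1$ general sections.

Embed $X$ using $\cO(1)$ and a very ample bundle on $V$. By Proposition \ref{prop:ind}, only hyperplanes from the first factor are needed. Hence, for every $k$, the Gromov--Witten cycles of $Y$ pushed forward to $V$ are computed from those of $V$ and of the intersections of general members of $|L|$.
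\end{example}

\begin{example}[Products of curves and projective spaces]
Let $X$ be a product of projectively embedded smooth curves and projective spaces. Its linear sections are disjoint unions of products of the same kind. Their invariants are known by \cite{OP}, \cite{GP1} and the product formula \cite{Beh2}. So Theorem \ref{thm:num} computes the invariants with ambient insertions of every smooth complete intersection in $X$, in all genera. Theorem \ref{thm:main} lifts the reduction to Chow, although a curve of positive genus has no K\"unneth decomposition of its diagonal in Chow.

If there are no curve factors, the linear sections are products of projective spaces. By \cite{GP1}, their cycles are sums of exterior products of tautological classes and monomials in the $H_j$. This property is preserved by (O1)--(O3). In this case we recover the theorem of Maulik--Ranganathan \cite[Theorem A]{MR} that complete intersections in $\bP$ have tautological Gromov--Witten cycles in Chow for ambient insertions.
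\end{example}

\end{document}
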